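\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diag}{diag}

\title{Strongly Regular Ramsey Graphs with the Parameters of Polar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We show that for every $d \geq 2$ there is a strongly regular graph with the
  parameters of the collinearity graph of $Sp(2d,2)$ in which all cliques have size
  $O(\log^2 v)$ and all cocliques have size $O(\log v)$, where $v$ is the number of vertices.
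  The same holds for the parameters of the affine polar graphs $VO^\pm(2d,2)$.
  For every fixed $\eps>0$ the graphs can be chosen such that the edge density between
  any two sets of at least $v^\eps$ vertices is $\frac12 + O(v^{-\delta})$ with $\delta>0$,
  which is the behaviour conjectured for Paley graphs.
  It follows that there are real equiangular tight frames which have the restricted
  isometry property beyond the square-root bottleneck. The construction is probabilistic.
\end{abstract}

\section{Introduction}

A graph is \textit{strongly regular} with parameters $(v,k,\lambda,\mu)$ if it has $v$ vertices,
is $k$-regular, and two distinct vertices have $\lambda$ or $\mu$ common neighbors, depending on
whether they are adjacent or not. The parameters carry the same information as the spectrum.
So we can look for new graphs with given parameters by conjugating a known adjacency matrix
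with a suitable orthogonal matrix. This is the idea behind the switchings of Godsil and McKay
\cite{GM}, of Wang, Qiu, and Hu \cite{WQH}, and of Ihringer and Simoens \cite{IS}.
Abiad and Haemers \cite{AH} applied it to the polar space $Sp(2d,2)$. Ihringer \cite{Ihringer} and
Ihringer and Munemasa \cite{IM} showed that the collinearity graphs of polar spaces of rank at least $3$,
and several graphs on non-isotropic points, are not determined by their parameters.

These results leave open how much of the geometry the parameters do determine.
The collinearity graph of $Sp(2d,2)$ has cliques of size about $\sqrt{v}$, and a switching with a small
switching set does not destroy them. The prolific constructions of Wallis \cite{Wallis} and
Fon-Der-Flaass \cite{FDF} start with a partition into cocliques of size at least about $\sqrt v$.
In contrast, Erd\H{o}s \cite{Erdos} showed that a random graph has no clique and no coclique
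on more than $O(\log v)$ vertices. Can a strongly regular graph come close to this?
We refer to Cameron \cite{Cameron} and to Cameron and Stark \cite{CS} for other ways in which
strongly regular graphs can resemble random graphs.

Eigenvalues do not help here, as the Delsarte bound for cliques and the Hoffman bound for cocliques
have product $v$ (cf.\ \cite{BvM}). The standard candidates are the Paley graphs of prime order. Their
clique number is believed to be polylogarithmic, but the best upper bound known to us is
about $\sqrt{v/2}$ \cite{DSW,HP}. We are not aware of any infinite family of strongly regular graphs
for which clique number and coclique number were both known to be $v^{o(1)}$.

We show that such graphs exist, and that they are cospectral with the most classical examples.
The collinearity graph of $Sp(2d,2)$ has the parameters
\begin{equation}\label{eq:sp}
\begin{aligned}
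  &v = 4^d-1, &\quad& k = 2^{2d-1}-2,\\
  &\lambda = 2^{2d-2}-3, && \mu = 2^{2d-2}-1,
\end{aligned}
\end{equation}
and for $\eta = \pm 1$ the affine polar graph $VO^\eta(2d,2)$ has the parameters
\begin{equation}\label{eq:vo}
\begin{aligned}
  &v = 4^d, &\quad& k = 2^{2d-1}+\eta 2^{d-1}-1,\\
  &\lambda = 2^{2d-2}+\eta 2^{d-1}-2, && \mu = 2^{2d-2}+\eta 2^{d-1}.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:ramsey}
  There is a constant $C$ such that for every $d \geq 2$, and for each of the three parameter sets
  in \eqref{eq:sp} and \eqref{eq:vo}, there is a strongly regular graph with these parameters in which
  every clique has at most $Cd^2$ vertices and every coclique has at most $Cd$ vertices.
\end{theorem}

Every graph has a clique or a coclique of size at least $\frac12\log_2 v$, so this is
best possible up to a factor $O(\log v)$. The constant which our proof gives is enormous.

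For sets of vertices $X$ and $Y$, let $e(X,Y)$ be the number of pairs $(x,y) \in X \times Y$ with $x$ adjacent to $y$.
The Paley graph conjecture (see \cite{CG}) predicts that Paley graphs of prime order satisfy the estimate
below for every $\eps>0$. For $\eps>\frac12$ it follows from the eigenvalues.

\begin{theorem}\label{thm:disc}
  For every $\eps>0$ there are $C, \delta>0$ such that for all large $d$, and for each of the three parameter sets,
  there is a graph as in Theorem~\ref{thm:ramsey} with
  \[
    \left| e(X,Y) - \tfrac12 |X||Y| \right| \leq v^{-\delta}|X||Y|
  \]
  for all sets $X$ and $Y$ of at least $v^\eps$ vertices.
\end{theorem}

An \textit{equiangular tight frame} is a set of unit vectors whose Gram matrix is a multiple of a projection
and has off-diagonal entries of constant absolute value. For $v$ such vectors in dimension about $v/2$, Gershgorin's
theorem shows that any $o(\sqrt v)$ of them are almost orthonormal. Bandeira, Fickus, Mixon, and Wong \cite{BFMW}
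studied whether equiangular tight frames can pass this square-root bottleneck, and
Bandeira, Mixon, and Moreira \cite{BMM} showed that the Paley frames do so, assuming a conjecture on character sums.
We obtain an unconditional existence result.

\begin{corollary}\label{cor:etf}
  There is a $\gamma>0$ such that for all large $v = 4^d$ there is an equiangular tight frame of $v$ vectors in
  $\RR^{(v-\sqrt v)/2}$ in which the Gram matrix $G$ of any set of at most $v^{1/2+\gamma}$ vectors satisfies
  $\|G-I\| \leq v^{-\gamma}$ in the operator norm.
\end{corollary}

The idea is as follows. We fix an orthogonal involution $S$ of $\RR^n$ and a large set of unit vectors
such that the matrix of $S$ with respect to \emph{any} orthonormal basis from this set is
a multiple of a Hadamard matrix. This property passes to tensor powers, where there are very many such bases, and we pick one at random.
The main point is to find a set of vectors in which cliques are so rare that a random basis avoids them.

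Several ingredients are borrowed. The polynomial in Section~\ref{sec:frames} is the one in Turyn's
product of Golay pairs \cite{Turyn}. Its iterates were studied by Ambainis \cite{Ambainis} and by O'Donnell et al.\ \cite{OSTWZ}.
Using iterated functions of low degree to obtain matrices of low rank without large constant submatrices is due to
Nisan and Wigderson \cite{NW}, and Lemma~\ref{lem:lift} is a simple case of the method of G\"o\"os et al.\ \cite{GLMWZ}.
Random subsets of tensor powers and of orthogonality graphs were used for Ramsey problems by
Alon and Szegedy \cite{AS} and by Conlon and Ferber \cite{CF}, and our twisted tensor product is
related to that of Di\c{t}\u{a} \cite{Dita}. What we add is a way of sampling which keeps the graph strongly regular.

Sections \ref{sec:frames} to \ref{sec:cliques} contain a self-contained proof of Theorem~\ref{thm:ramsey}.
In Section~\ref{sec:disc} we deduce Theorem~\ref{thm:disc} and Corollary~\ref{cor:etf}, using one result from additive combinatorics.

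\section{Flat Frames}\label{sec:frames}

\begin{definition}\label{def:frame}
  A \textit{flat frame} of \textit{dimension} $n$ consists of a finite set $\Omega$, a map $u\colon \Omega \to \RR^n$, and a
  symmetric orthogonal $n \times n$ matrix $S$ with the following properties.
  \begin{enumerate}
    \item[(F1)] The \textit{sign matrix} $M(x,y) = \sqrt{n}\, u(x)^T S u(y)$, where $x,y \in \Omega$, has entries $\pm1$, and $M(x,x)=1$ for all $x$.
    \item[(F2)] There is a permutation $x \mapsto \bar x$ of $\Omega$ with $u(\bar x) = -u(x)$.
    \item[(F3)] There is a random sequence $(x^1,\ldots,x^n)$ of elements of $\Omega$ such that each $x^i$ is uniformly
      distributed on $\Omega$ and $u(x^1),\ldots,u(x^n)$ are always orthonormal. We call it a \textit{random basis}.
    \item[(F4)] There is a $\xi \in \RR^n$ with $S\xi=\xi$ and $u(x)^T\xi = \pm1$ for all $x \in \Omega$.
  \end{enumerate}
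\end{definition}

Our first example comes from the symplectic polar space. For $b \geq 1$ let $\langle\ ,\ \rangle$ be a
non-degenerate alternating form on $\FF_2^{2b}$, and let $H_b$ be the matrix with entries
$(-1)^{\langle a,a' \rangle}$ for $a,a' \in \FF_2^{2b}$. This is a symmetric Hadamard matrix with ones on the diagonal.
If $Q$ is a quadratic form of type $\eta = \pm1$ with polar form $\langle\ ,\ \rangle$, then
\begin{equation}\label{eq:bent}
  \sum_{a'} (-1)^{\langle a,a'\rangle + Q(a')} = (-1)^{Q(a)} \sum_{a'} (-1)^{Q(a+a')} = \eta 2^b (-1)^{Q(a)}.
\end{equation}
So $H_b$ has an eigenvector with entries $\pm1$ for each of its eigenvalues $\pm 2^b$.

Let $N=4^b$, and let $(e_a)$ be the standard basis of $\RR^N$, indexed by $\FF_2^{2b}$. Set
\begin{align*}
  &\Omega_0 = \FF_2^{2b} \times \{\pm1\}, && u(a,s) = s e_a, && S = H_b/\sqrt N.
\end{align*}
This is a flat frame of dimension $N$. Indeed, (F1) and (F2) are clear. For (F3) choose $(w,s) \in \Omega_0$ uniformly at random and take
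the elements $(a+w,s)$ with $a \in \FF_2^{2b}$. Property (F4) follows from \eqref{eq:bent}.
Its sign matrix $M_0 = H_b \otimes \left(\begin{smallmatrix} 1 & -1\\ -1 & 1\end{smallmatrix}\right)$ has operator norm $2\sqrt N$.

For $z \in \{\pm1\}^4$ define
\[
  g(z_1,z_2,z_3,z_4) = \tfrac12 (z_1z_2 + z_1z_4 + z_3z_2 - z_3z_4).
\]
This equals $z_1z_2$ if $z_2=z_4$, and $z_3z_2$ otherwise. Hence, $g$ takes values in $\{\pm1\}$, and $g(1,1,1,1)=1$.

\begin{lemma}\label{lem:square}
  Suppose that there is a flat frame of dimension $n$ on $\Omega$ with sign matrix $M$. Then there is a flat frame of
  dimension $4n^2$ on $\Omega^4$ with sign matrix
  \[
    M'(x,y) = g\big(M(x_1,y_1), M(x_2,y_2), M(x_3,y_3), M(x_4,y_4)\big).
  \]
\end{lemma}
\begin{proof}
  For $x \in \Omega^4$ write $u_i = u(x_i)$. Identify $(\RR^n \oplus \RR^n) \otimes (\RR^n \oplus \RR^n)$ with the
  sum of four copies of $\RR^n \otimes \RR^n$, and set
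  \begin{align*}
    u'(x) &= \frac{u_1 \oplus u_3}{\sqrt2} \otimes \frac{u_2 \oplus u_4}{\sqrt2}
           = \tfrac12 (u_1 \otimes u_2,\ u_1 \otimes u_4,\ u_3 \otimes u_2,\ u_3 \otimes u_4),\\
    S' &= \diag(S \otimes S,\ S \otimes S,\ S \otimes S,\ -S \otimes S).
  \end{align*}
  Then $S'$ is symmetric and orthogonal. With $z_i = M(x_i,y_i)$ we have
  \[
    2n\, u'(x)^T S' u'(y) = 2n \cdot \frac{1}{4n} (z_1z_2 + z_1z_4 + z_3z_2 - z_3z_4) = g(z_1,z_2,z_3,z_4),
  \]
  which gives (F1). For (F2) map $x$ to $(\bar x_1, x_2, \bar x_3, x_4)$. For (F4) take $(2\xi \otimes \xi, 0, 0, 0)$.

  It remains to show (F3). Let $(x_1^i)_i, \ldots, (x_4^i)_i$ be four independent random bases of $\Omega$.
  The $2n$ vectors $(u(x_1^i) \oplus \pm u(x_3^i))/\sqrt2$ are orthonormal, and so are the $2n$ vectors
  $(u(x_2^j) \oplus \pm u(x_4^j))/\sqrt2$. Hence, the $4n^2$ elements
  \[
    (x_1^i, x_2^j, y_3, y_4) \quad\text{with}\quad y_3 \in \{x_3^i, \bar x_3^i\},\quad y_4 \in \{x_4^j, \bar x_4^j\}
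  \]
  have orthonormal images under $u'$. Each of them is uniformly distributed on $\Omega^4$.
\end{proof}

Let $f_0(z) = z$. Let $f_{\ell+1}$ be the function of $4^{\ell+1}$ variables which we obtain by substituting four
copies of $f_\ell$, on disjoint blocks of variables, into $g$. Applying Lemma~\ref{lem:square} $\ell$ times to our example, we
obtain a flat frame on $\Omega_0^m$, where $m=4^\ell$, with dimension and sign matrix
\begin{equation}\label{eq:iter}
  n = \tfrac14 (4N)^{2^\ell}, \qquad M_\ell(x,y) = f_\ell\big(M_0(x_1,y_1),\ldots,M_0(x_m,y_m)\big).
\end{equation}
Notice that $n$ is a power of $4$.

\section{Submatrices of Rank One}\label{sec:rect}

Let $M$ be a matrix with entries $\pm1$ whose rows and columns are indexed by a finite set $\Omega$. For $X \subseteq \Omega$ write
$\dens X = |X|/|\Omega|$. We say that $M$ has \textit{rank one on} $X \times Y$ if there are signs $p(x)$ and $q(y)$ such that
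$M(x,y) = p(x)q(y)$ for all $x \in X$ and $y \in Y$. Let $\area(M)$ be the maximum of $\dens X \cdot \dens Y$ over all such pairs $X,Y$.

A Hadamard matrix of order $n$ has area at least $1/n$, as we can take a single row.
We will need a flat frame of dimension $n$ whose sign matrix has area well below $1/n^2$.
The reason for its existence is that each application of Lemma~\ref{lem:square} roughly squares the dimension, but cubes the area.

\begin{lemma}\label{lem:cert}
  If we fix fewer than $3^\ell$ variables of $f_\ell$, then the resulting function is not constant.
\end{lemma}
\begin{proof}
  First we show that $g$ is not constant after fixing two variables. If we fix $z_2$ and $z_4$, then $g$ becomes $\pm z_1$ or $\pm z_3$.
  If we fix $z_1$ and $z_3$, then $g$ becomes $\pm z_2$ or $\pm z_4$. In all other cases the product of the two
  free variables has a non-zero coefficient.

  The assertion is clear for $\ell=0$. If fewer than $3^{\ell+1}$ variables of $f_{\ell+1}$ are fixed, then at least two of the four blocks
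  contain fewer than $3^\ell$ fixed variables. By induction, $f_\ell$ takes both values on each of these two blocks, so $f_{\ell+1}$ is not constant.
\end{proof}

\begin{lemma}\label{lem:lift}
  Let $m=4^\ell$ and $N \geq 4m^2$. Then $\area(M_\ell) \leq 4\,(4m^2/N)^{3^\ell}$.
\end{lemma}
\begin{proof}
  If $M_\ell$ has rank one on $X \times Y$, then it is constant on the product of a subset of $X$ and a subset of $Y$, each of at least half the size.
  So it suffices to show that $\dens X \cdot \dens Y \leq (4m^2/N)^{3^\ell}$ if $X, Y \subseteq \Omega_0^m$ are non-empty and $M_\ell$ is constant on $X \times Y$.

  For $I \subseteq \{1,\ldots,m\}$, let $p_X(I)$ be the largest proportion of elements of $X$ which have the same restriction to $I$.
  Set $T = 16m^2N$, and choose $I$ such that $p_X(I)\,p_Y(I)\,T^{|I|}$ is maximal. This maximum is at least $1$, the value for the empty set.
  As $|\Omega_0| = 2N$, we have $p_X(I) \leq (2N)^{-|I|}/\dens X$, and similarly for $Y$. Hence,
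  \[
    \dens X \cdot \dens Y \leq \left(\frac{T}{4N^2}\right)^{|I|} = \left(\frac{4m^2}{N}\right)^{|I|}.
  \]
  It remains to show that $|I| \geq 3^\ell$.

  Let $X' \subseteq X$ and $Y' \subseteq Y$ be largest subsets with constant restriction to $I$. Let $x \in X'$ and $y \in Y'$ be independent
  and uniformly distributed, and set $z_j = M_0(x_j,y_j)$. Then $z_j$ is constant for $j \in I$.
  Let $J$ be disjoint from $I$. We have $p_X(I \cup J) \geq p_X(I)\,p_{X'}(J)$, and similarly for $Y$, so the choice of $I$ implies
  $p_{X'}(J)\,p_{Y'}(J) \leq T^{-|J|}$. Let $P$ and $P'$ be the distributions of the restrictions of $x$ and $y$ to $J$, considered as vectors.
  Then $\|P\|^2 \leq p_{X'}(J)$ and $\|P'\|^2 \leq p_{Y'}(J)$. Thus,
  \[
    \Big| \EE \prod_{j \in J} z_j \Big| = \big| P^T M_0^{\otimes |J|} P' \big| \leq (2\sqrt N)^{|J|}\, T^{-|J|/2} = (2m)^{-|J|}.
  \]
  Now let $\zeta_j$, $j \notin I$, be arbitrary signs. Expanding the product gives
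  \[
    \EE \prod_{j \notin I} (1+\zeta_j z_j) \geq 1 - \sum_{J \neq \varnothing} (2m)^{-|J|} \geq 2 - \Big(1+\frac1{2m}\Big)^m \geq 2-\sqrt e > 0.
  \]
  So with positive probability $z_j = \zeta_j$ for all $j \notin I$. As $f_\ell(z_1,\ldots,z_m) = M_\ell(x,y)$ is constant,
  $f_\ell$ becomes constant when we fix the variables in $I$. By Lemma~\ref{lem:cert}, $|I| \geq 3^\ell$.
\end{proof}

\begin{lemma}\label{lem:tensor}
  For any two square matrices $M$ and $M'$ with entries $\pm1$ we have $\area(M \otimes M') \leq \area(M)\area(M')$.
\end{lemma}
\begin{proof}
  Let $\Omega$ and $\Omega'$ be the index sets. Suppose that $X, Y \subseteq \Omega \times \Omega'$ are non-empty and that
  $M(x,y)M'(x',y') = p(x,x')\,q(y,y')$ on $X \times Y$.
  Let $X_1 = \{x : (x,x_0') \in X\}$, where $x_0'$ is chosen to make this set largest, and let $X_2$ be the projection of $X$ to $\Omega'$.
  Let $Y_1$ be the projection of $Y$ to $\Omega$, and let $Y_2 = \{y' : (y_0,y') \in Y\}$, where $y_0$ is chosen to make this set largest.
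  Then $|X| \leq |X_1||X_2|$ and $|Y| \leq |Y_1||Y_2|$.

  For each $y \in Y_1$ fix a $y'$ with $(y,y') \in Y$. For $x \in X_1$ we get
  $M(x,y) = p(x,x_0') \cdot q(y,y')M'(x_0',y')$, and the last two factors only depend on $y$.
  So $M$ has rank one on $X_1 \times Y_1$. By symmetry, $M'$ has rank one on $X_2 \times Y_2$.
\end{proof}

\begin{theorem}\label{thm:frame}
  For every $c \geq 2$ there is a flat frame whose dimension $n \geq 4$ is a power of $4$ and whose sign matrix $M$ satisfies
  $\area(M^{\otimes j}) \leq n^{-2cj}$ for all $j \geq 0$.
\end{theorem}
\begin{proof}
  Choose $\ell$ with $3^\ell > 2c \cdot 2^\ell$. By \eqref{eq:iter} and Lemma~\ref{lem:lift}, we have $\area(M_\ell) \leq n^{-2c}$ if $N$ is large enough.
  Now apply Lemma~\ref{lem:tensor}.
\end{proof}

\section{Hadamard Matrices from Random Bases}\label{sec:random}

From now on we fix $c \geq 2$ and a flat frame $(\Omega,u,S)$ as in Theorem~\ref{thm:frame}. Set $\rho = |\Omega|$.
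We call the elements of $\Omega^j$ \textit{words}, and for a word $x$ we write $u(x) = u(x_1) \otimes \cdots \otimes u(x_j)$.

We define random sets $V_j \subseteq \Omega^j$. The set $V_0$ consists of the empty word.
To obtain $V_{j+1}$, choose for every $p \in V_j$ a random basis $(x^1,\ldots,x^n)$, independently of all other choices, and
replace $p$ by the $n$ words $(p,x^1),\ldots,(p,x^n)$. So $V_t$ is the set of leaves of a tree, and $|V_t| = n^t$.
By (F3), every $K \subseteq \Omega^j$ satisfies
\begin{equation}\label{eq:mean}
  \EE\, |K \cap V_j| = n^j \dens K.
\end{equation}
Let $H$ be the principal submatrix of $M^{\otimes t}$ on $V_t$.

\begin{lemma}\label{lem:had}
  The matrix $H$ is a symmetric Hadamard matrix with ones on the diagonal. It has an eigenvector with entries $\pm1$ for the eigenvalue $n^{t/2}$.
\end{lemma}
\begin{proof}
  At the first position where two words of $V_t$ differ, they have two different elements of the same basis.
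  Hence, the $n^t$ vectors $u(x)$, $x \in V_t$, are the columns of an orthogonal matrix $U$. We have
  $H = n^{t/2}\, U^T S^{\otimes t} U$, so $H$ is symmetric and $H^2 = n^t I$. The entries are as required by (F1).
  By (F4), $U^T \xi^{\otimes t}$ is the eigenvector.
\end{proof}

The following remark is not needed for the proofs, but it explains the relation to switching.
The vectors of the leaves below a word $p \in V_j$ span $u(p) \otimes \RR^{n^{t-j}}$, whatever bases we choose.
So changing the basis at $p$ replaces $H$ by $Q^THQ$, where $Q$ is orthogonal and agrees with the identity outside the positions of these leaves.
If we use the standard basis of $\Omega_0$ at every place in Lemma~\ref{lem:square} and in the tree, then $H$ is one of the symplectic
matrices $H_b$, up to reordering and changing signs of rows and columns. In this sense $H$ arises from a polar space by
random switchings on sets of sizes $n, n^2, \ldots, n^t$.

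Next we show that the submatrices of rank one are covered by few sets.
Write $M(x,y) = (-1)^{D(x,y)}$ with $D$ a matrix over $\FF_2$. Let $\varphi\colon \Omega^t \to (\FF_2^\Omega)^t$ map a word
to the sequence of the unit vectors of its entries, and let $\beta$ be the bilinear form with matrix $\diag(D,\ldots,D)$. Then
\begin{equation}\label{eq:bil}
  M^{\otimes t}(x,y) = (-1)^{\beta(\varphi(x),\varphi(y))},
\end{equation}
where $\beta$ is a form on a space of dimension $\rho t$.
The \textit{closure} of a non-empty set $X \subseteq \Omega^t$ is the set of all words whose image under $\varphi$ lies in the affine span of $\varphi(X)$.
A set is \textit{closed} if it is a closure.

\begin{lemma}\label{lem:closed}
  There are at most $\exp((t+1)^2\rho \ln \rho)$ closed sets. If $M^{\otimes t}$ has rank one on $X \times Y \neq \varnothing$, then it
  has rank one on the product of the closures of $X$ and $Y$.
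\end{lemma}
\begin{proof}
  The affine span of $\varphi(X)$ is spanned by the images of at most $\rho t+1$ words, so there are at most $\rho^{t(\rho t+1)}$ closed sets.
  A matrix with entries $\pm 1$ has rank one if and only if the four entries of each $2 \times 2$ submatrix have product $1$.
  By \eqref{eq:bil}, this means that $\beta(\varphi(x)+\varphi(x'), \varphi(y)+\varphi(y')) = 0$ for all $x,x' \in X$ and $y,y' \in Y$.
  This condition is inherited by affine spans.
\end{proof}

\begin{lemma}\label{lem:tail}
  Let $\tau = 1/(10n)$. If $M^{\otimes t}$ has rank one on $K \times K$, then for every $s$ the probability that $|K \cap V_t| \geq s$ is at most $2e^{-\tau s}$.
\end{lemma}
\begin{proof}
  Call $K \subseteq \Omega^j$ \textit{aligned} if $M^{\otimes j}$ has rank one on $K \times K$, and write $w(K) = n^j \dens K$.
  By Theorem~\ref{thm:frame}, an aligned set satisfies
  \begin{equation}\label{eq:sub}
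    w(K) \leq n^{j-cj} \leq 2^{-j}.
  \end{equation}
  Set $c_0 = e^\tau$ and $c_j = c_{j-1}\exp(2\tau n\, 2^{1-j})$. Then $\ln c_j \leq \tau + 4\tau n \leq \frac12$, so $c_j \leq 2$ for all $j$.

  \textbf{Claim.} Every aligned $K \subseteq \Omega^j$ satisfies $\EE\, e^{\tau|K \cap V_j|} \leq 1+\tau c_j w(K)$.

  The claim gives $\EE\, e^{\tau|K \cap V_t|} \leq 2$, so the lemma follows from it by Markov's inequality.

  We show the claim by induction on $j$. For $j=0$ it follows from $e^\tau \leq 1+\tau e^\tau$. Let $j \geq 1$.
  For $x \in \Omega$ the set $K_x = \{y \in \Omega^{j-1} : (x,y) \in K\}$ is aligned. Condition on the basis $(x^1,\ldots,x^n)$ chosen for the empty word.
  The trees below $x^1,\ldots,x^n$ are independent copies of $V_{j-1}$. Hence, the conditional expectation of $e^{\tau|K \cap V_j|}$ is at most
  \[
    \prod_{i=1}^n \big(1+\tau c_{j-1} w(K_{x^i})\big) \leq e^\theta \leq 1+\theta e^\theta,
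    \quad\text{where } \theta = \tau c_{j-1} \sum_{i=1}^n w(K_{x^i}).
  \]
  By \eqref{eq:sub}, $\theta \leq 2\tau n\, 2^{1-j}$, so $e^\theta \leq c_j/c_{j-1}$. As each $x^i$ is uniformly distributed,
  $\EE\,\theta = \tau c_{j-1} w(K)$. The claim follows.
\end{proof}

\begin{theorem}\label{thm:had}
  There is a constant $C_0$, depending only on $c$, such that for every $t \geq 0$ the following statements hold simultaneously with probability at least $\frac12$.
  \begin{enumerate}
    \item If $H$ has rank one on $K \times K$, then $|K| \leq C_0(t+1)^2$.
    \item If $H$ has rank one on $X \times Y$, then $\min(|X|,|Y|) \leq C_0(t+1)^2\, n^{t/c+1}$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Let $C_0$ be an integer with $\tau C_0 \geq \rho\ln\rho+3$, and set $s = C_0(t+1)^2$. By Lemma~\ref{lem:closed}, the
  number of closed sets times $2e^{-\tau s}$ is at most $2e^{-3} < \frac14$.

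  If $H$ has rank one on $K \times K$, then the closure of $K$ is aligned. By Lemma~\ref{lem:tail}, the probability that some aligned closed set contains
  $s$ words of $V_t$ is less than $\frac14$. This deals with the first statement.

  For the second statement set $h = \lceil t/c \rceil$. For $X \subseteq \Omega^t$ and $p \in \Omega^{t-h}$ let $X_p = \{y \in \Omega^h : (p,y) \in X\}$.
  Call $X$ \textit{thin} if $\dens X_p \leq n^{-ch}$ for all $p$. If $M^{\otimes t}$ has rank one on $X \times Y$, then $M^{\otimes h}$ has
  rank one on $X_p \times Y_{p'}$ for all $p$ and $p'$. So by Theorem~\ref{thm:frame}, at least one of $X$ and $Y$ is thin.
  By Lemma~\ref{lem:closed}, it therefore suffices to show that $|X \cap V_t| \leq sn^h$ for all thin closed sets $X$.

  Fix such a set $X$ and condition on $V_{t-h}$. The trees below the $n^{t-h}$ words $p \in V_{t-h}$ are independent copies of $V_h$.
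  By \eqref{eq:mean}, the tree below $p$ meets $X_p$ with probability at most $n^{h-ch}$. These probabilities sum to at most $n^{t-ch} \leq 1$.
  Hence, the probability that this happens for at least $s$ words $p$ is at most $1/s! \leq 2e^{-\tau s}$. Otherwise, $|X \cap V_t| \leq sn^h$.
  Summing over $X$, we see that the second statement also fails with probability less than $\frac14$.
\end{proof}

\section{Cliques and Cocliques}\label{sec:cliques}

Let $d \geq 2$, and write $4^d = 4^b n^t$ with $t \geq 0$ and $4 \leq 4^b \leq n$. (From here on $b$ has this meaning.) Notice that $t+1 \leq d$.
Fix a matrix $H$ of order $n^t$ which satisfies both statements of Theorem~\ref{thm:had}. For a vector $\sigma$ of $4^d$ signs, define
\[
  H_\sigma(x,y) = \sigma(x)\,\sigma(y)\,(H_b \otimes H)(x,y).
\]
By Lemma~\ref{lem:had}, $H_\sigma$ is a symmetric Hadamard matrix of order $4^d$ with ones on the diagonal.
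Let $\Gamma_\sigma$ be the graph in which distinct $x$ and $y$ are adjacent if $H_\sigma(x,y)=1$.
The next lemma is the standard passage from Hadamard matrices to strongly regular graphs (cf.\ \cite{BvM}).

\begin{lemma}\label{lem:srg}
  For each of the three parameter sets in \eqref{eq:sp} and \eqref{eq:vo} there is a $\sigma$ such that $\Gamma_\sigma$, or $\Gamma_\sigma$ with one
  vertex removed, is strongly regular with these parameters.
\end{lemma}
\begin{proof}
  Let $\sigma$ be the row of $H_b \otimes H$ with index $o$. Then row $o$ and column $o$ of $H_\sigma$ consist of ones.
  So every other row $x$ has $2^{2d-1}$ ones, two of which are in the columns $o$ and $x$.
  Two distinct rows $x,y \neq o$ have $2^{2d-2}$ common ones. One of these is in column $o$. The columns $x$ and $y$ both count if $x$ and $y$ are adjacent,
  and neither counts otherwise. Hence, removing $o$ gives the parameters \eqref{eq:sp}.

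  By \eqref{eq:bent} and Lemma~\ref{lem:had}, $H_b \otimes H$ has an eigenvector $\sigma$ with entries $\pm1$ for the eigenvalue $\eta 2^d$.
  Then all rows of $H_\sigma$ sum to $\eta 2^d$. So every row has $2^{2d-1}+\eta 2^{d-1}$ ones, and two distinct rows have
  $\frac14(4^d+2\eta 2^d)$ common ones. Taking the diagonal into account as before, we obtain the parameters \eqref{eq:vo}.
\end{proof}

\begin{lemma}\label{lem:rank}
  Write $H_\sigma(x,y) = (-1)^{D_\sigma(x,y)}$. Then $D_\sigma$ has rank at most $(\rho+4)d$ over $\FF_2$.
\end{lemma}
\begin{proof}
  The matrix $D_\sigma$ is the sum of a matrix of rank at most $\rho t$ by \eqref{eq:bil}, a matrix of rank at most $2b$ coming from $H_b$,
  and two matrices of rank at most $1$ coming from $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
  Take $c=2$. By Lemma~\ref{lem:srg}, it suffices to bound the cliques and cocliques of $\Gamma_\sigma$ for arbitrary $\sigma$.

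  Let $K$ be a clique. Then $H_b \otimes H$ has rank one on $K \times K$. Split $K$ into at most $4^b \leq n$ parts according to the coordinate which belongs to $H_b$.
  Each part gives a principal submatrix of $H$ of rank one. By Theorem~\ref{thm:had}, $|K| \leq nC_0d^2$.

  Let $K$ be a coclique. The principal submatrix of $D_\sigma$ on $K$ has zeros on the diagonal and ones elsewhere, so its rank over $\FF_2$ is at least $|K|-1$.
  By Lemma~\ref{lem:rank}, $|K| \leq (\rho+4)d+1$.
\end{proof}

Only the choice of $c=2$ fixed the constant here. The same proof applies to every $c \geq 2$, with a constant which depends on $c$.

\section{Edge Distribution and Equiangular Lines}\label{sec:disc}

Theorem~\ref{thm:had} excludes large complete and large empty bipartite subgraphs. As $D_\sigma$ has logarithmic rank, this also excludes
large pairs of sets with the wrong edge density. This implication is due to Ben-Sasson and Ron-Zewi \cite{BR}.
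They derived the following statement from the polynomial Freiman--Ruzsa conjecture over $\FF_2$, which has since been proved by
Gowers, Green, Manners, and Tao \cite{GGMT}.

\begin{theorem}[Approximate duality \cite{BR,GGMT}]\label{thm:dual}
  For every $\alpha>0$ there is a $\zeta>0$ such that the following holds for all large $r$. Suppose that $A,B \subseteq \FF_2^r$ have more than
  $2^{\alpha r}$ elements each and
  \[
    \Big| \sum_{a \in A} \sum_{a' \in B} (-1)^{a \cdot a'} \Big| \geq 2^{-\zeta r}|A||B|.
  \]
  Then there are $A' \subseteq A$ and $B' \subseteq B$ with $|A'| \geq 2^{-\alpha r}|A|$ and $|B'| \geq 2^{-\alpha r}|B|$ such that $a \cdot a'$ is constant on $A' \times B'$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
  Take $c = \max(2, 4/\eps)$ and the graph from Lemma~\ref{lem:srg}. It satisfies the bounds of Theorem~\ref{thm:ramsey} with a constant depending on $\eps$.
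  We have $2^d \leq v \leq 4^d$ and $n^t \leq v$.

  Suppose that $H_\sigma$ is constant on $X' \times Y'$. In each of $X'$ and $Y'$, a proportion of at least $1/n$ of the elements have the same coordinate for $H_b$.
  These elements give a submatrix of $H$ of rank one. By Theorem~\ref{thm:had}, for large $d$ we have
  \begin{equation}\label{eq:bip}
    \min(|X'|,|Y'|) \leq C_0 n^2 d^2 v^{1/c} < v^{\eps/2}.
  \end{equation}

  Let $r = (\rho+4)d$. By Lemma~\ref{lem:rank}, there are maps $\psi$ and $\psi'$ to $\FF_2^r$ with $D_\sigma(x,y) = \psi(x) \cdot \psi'(y)$.
  Both are injective, as a Hadamard matrix has no repeated rows or columns.
  Set $\alpha = \eps/(2\rho+8)$, so $2^{\alpha r} \leq v^{\eps/2}$, and let $\zeta$ be as in Theorem~\ref{thm:dual}.
  Set $\delta = \min(\zeta, \eps/2)$, so $2^{-\zeta r} \leq v^{-\delta}$. We claim that for large $d$,
  \begin{equation}\label{eq:disc}
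    \Big| \sum_{x \in X} \sum_{y \in Y} H_\sigma(x,y) \Big| \leq v^{-\delta}|X||Y| \qquad \text{if } |X|,|Y| \geq v^\eps.
  \end{equation}
  Otherwise, Theorem~\ref{thm:dual} applies to $\psi(X)$ and $\psi'(Y)$. It gives sets $X'$ and $Y'$ of size at least $v^{\eps/2}$ such that $H_\sigma$ is
  constant on $X' \times Y'$. This contradicts \eqref{eq:bip}.

  Finally,
  \[
    e(X,Y) - \tfrac12|X||Y| = \tfrac12 \sum_{x \in X} \sum_{y \in Y} H_\sigma(x,y) - |X \cap Y|,
  \]
  and $|X \cap Y| \leq v^{-\eps}|X||Y| \leq \frac12 v^{-\delta}|X||Y|$ for large $d$.
\end{proof}

To pass from \eqref{eq:disc} to the restricted isometry property we follow \cite{BMM}, which builds on the work of Bourgain et al.\ \cite{BDFKK}.

\begin{proof}[Proof of Corollary~\ref{cor:etf}]
  Take $H_\sigma$ as in the previous proof, for the parameters \eqref{eq:vo} and $\eps = \frac14$. Then $v = 4^d$, and \eqref{eq:disc} holds with some $\delta \leq \frac18$.
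  The matrix $H_\sigma$ has the eigenvalues $\pm\sqrt v$ and trace $v$, so $-\sqrt v$ has multiplicity $(v-\sqrt v)/2$. Hence,
  \[
    (\sqrt v\, I - H_\sigma)/(\sqrt v-1)
  \]
  is the Gram matrix of an equiangular tight frame of $v$ vectors in $\RR^{(v-\sqrt v)/2}$.

  Let $\gamma = \delta/3$, and let $Z$ be a set of at most $v^{1/2+\gamma}$ indices. Set $\theta = v^{1/2-2\gamma}$. For all $X,Y \subseteq Z$ we have
  \[
    \Big| \sum_{x \in X} \sum_{y \in Y} H_\sigma(x,y) \Big| \leq \theta \sqrt{|X||Y|}.
  \]
  If $|X|,|Y| \geq v^{1/4}$, then this follows from \eqref{eq:disc}. Otherwise, it follows from $\sqrt{|X||Y|} \leq v^{3/8+\gamma/2} \leq \theta$.

  A non-negative vector $a$ supported on $Z$, with entries $a_1 \geq a_2 \geq \cdots$, is a linear combination of the characteristic vectors of its $i$ largest positions,
  with the non-negative coefficients $a_i - a_{i+1}$. We have
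  \[
    \sum_i (a_i-a_{i+1})\sqrt i = \sum_i a_i \big(\sqrt i - \sqrt{i-1}\big) \leq \sum_i \frac{a_i}{\sqrt i} \leq \|a\| \sqrt{1+\ln v}.
  \]
  Splitting an arbitrary vector $a$ supported on $Z$ into its positive and its negative part, we obtain $|a^T H_\sigma a| \leq 2(1+\ln v)\,\theta\,\|a\|^2$.
  So the Gram matrix $G$ of the vectors indexed by $Z$ satisfies
  \[
    \|G-I\| \leq \frac{1+2(1+\ln v)\theta}{\sqrt v-1} \leq v^{-\gamma}
  \]
  for large $v$.
\end{proof}

\section{Future Work}

We do not know if there is an infinite family of strongly regular graphs in which all cliques and all cocliques have size $O(\log v)$.
Our construction seems unsuitable for this, since many of the small subtrees at the bottom of $V_t$ are equal, and their cliques can be combined.
It would also be interesting to have explicit graphs as in Theorem~\ref{thm:ramsey}.

Lemma~\ref{lem:square} uses that there are only two signs. Is there an analogue of Theorem~\ref{thm:ramsey} for polar spaces over $\FF_q$ with $q>2$ fixed,
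for the graphs on non-isotropic points in \cite{IM}, or for the parameters of Paley graphs?
Lastly, the graphs in Theorem~\ref{thm:disc} depend on $\eps$. We ask for one family of strongly regular graphs which satisfies the estimate for all $\eps>0$.

\end{document}
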